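\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\oA}{\overline{\mathcal A}}
\newcommand{\cP}{\mathcal P}
\newcommand{\DR}{\mathsf{logDR}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Hom}{\operatorname{Hom}}
\title{Identities among logarithmic double ramification cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\DR_{g,A}$ be the logarithmic double ramification cycle of a vector of integers $A$. Products of these cycles govern the logarithmic Gromov--Witten theory of toric varieties. They are known to be invariant under a change of basis in the lattice of vectors, and to become polynomial in $A$ after multiplication by $\lambda_g$.

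We determine all polynomial identities satisfied by $A\mapsto\DR_{g,A}$, in every genus. The ideal of identities is generated by the two known families and by one Hecke relation of degree $g+1$ for each prime. More generally, we give a presentation and a basis of the ring generated by Hodge classes and Abel--Jacobi pullbacks of the zero section on the powers of the universal degenerating abelian variety, in all torus ranks.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Higher double ramification cycles}

Fix $g\ge1$. For $n\geq 1$, let $\mathsf N_{g,n}$ be the lattice of vectors $A=(a_1,\dots,a_n)\in\Z^n$ with sum $k(2g-2+n)$ for some integer $k$. The line bundle
$$(\omega_C^{\log})^{\otimes k}\Big(-\sum_{i=1}^n a_ix_i\Big)$$
defines a rational section $\sigma_A$ of the universal Jacobian over $\oM_{g,n}$, additive in $A$. The virtual class of its zero locus is the double ramification cycle \cite{JPPZ}. Holmes \cite{Ho} lifted it to a class
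$$\DR_{g,A}\in\mathsf{logCH}^g(\oM_{g,n}),$$
and Holmes, Molcho, Pandharipande, Pixton and Schmitt \cite{HMPPS} found a formula for the lift.

The lift is needed in order to multiply. The products $\DR_{g,A_1}\cdots\DR_{g,A_m}$ and their pushforwards to $\oM_{g,n}$ are the \emph{higher double ramification cycles} \cite{HPS,HS,MR}. The log Gromov--Witten classes of toric varieties of dimension $m$ are computed from them \cite{RU}. Every identity among these products yields, by the formula of \cite{HMPPS}, an explicit relation in the logarithmic tautological ring. One such identity is used in this way in \cite[Section 9.2]{HMPPS}. We answer the following question: \emph{what are all the identities?}

\subsection{Identities}

Let $\mathsf F_s=\Q[D_a : a\in\Z^s]$ be the polynomial ring with one variable for each vector. A homomorphism $\varphi:\Z^s\to\mathsf N_{g,n}$ defines a substitution
$$\mathsf F_s\to\mathsf{logCH}^*(\oM_{g,n}),\qquad D_a\mapsto\DR_{g,\varphi(a)}.$$
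An \emph{identity} in genus $g$ is an element of $\mathsf F_s$ which maps to zero for all $n$ and all $\varphi$. Two families are known. The first is
\begin{equation}\tag{M}
D_a-D_{-a},\qquad D_aD_b-D_{a+b}D_b,
\end{equation}
by \cite{HPS}. The second comes from Hain's formula in compact type \cite{Ha,GZ} and the equality $\DR_{g,0}=(-1)^g\lambda_g$:
\begin{equation}\tag{P}
D_0\sum_i c_iD_{a_i},\qquad\text{whenever }\ \sum_i c_i\,a_i^{2g}=0\ \text{ in }\operatorname{Sym}^{2g}\Q^s .
\end{equation}
In particular, (P) contains $D_0^2$.

For a lattice $\Lambda$ with basis $b_1,\dots,b_m$ and a homomorphism $a:\Lambda\to\Z^s$, let $D(a)=\prod_j D_{a(b_j)}$. Modulo (M), the basis does not matter. We write $D(\Lambda)$ when $a$ is the inclusion of a subgroup. We define $\DR_g(A)$ for $A:\Lambda\to\mathsf N_{g,n}$ in the same way.

\subsection{Hecke relations}

Let $p$ be a prime and $0\le h\le g$. For a subspace $W\subseteq\F_p^{h+1}$ of dimension $w$, let $\Lambda_W\subseteq\Z^{h+1}$ be its preimage. For $a:\Z^{h+1}\to\Z^s$, define
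\begin{equation}\tag{H$_h$}
\sum_{W\subseteq\F_p^{h+1}}(-1)^w\,p^{\binom w2+(2g-h)w}\,D(a|_{\Lambda_W}).
\end{equation}

\begin{introtheorem}\label{A}
For every prime $p$, every $0\le h\le g$ and every $A:\Z^{h+1}\to\mathsf N_{g,n}$,
$$\lambda_{g-h}\sum_{W\subseteq\F_p^{h+1}}(-1)^w\,p^{\binom w2+(2g-h)w}\,\DR_g(A|_{\Lambda_W})=0\ \in\ \mathsf{logCH}^*(\oM_{g,n}).$$
\end{introtheorem}

For $h=0$, this is the homogeneity $\lambda_g\DR_{g,pA}=p^{2g}\lambda_g\DR_{g,A}$. For $h=g$, the Hodge class is $1$, so (H$_g$) is an identity.

The closest earlier result is due to Blomme, Carocci and Urundolil Kumaran \cite{BCU}. They split the double-double ramification cycle according to the Weil pairing and prove a multiple cover formula for the pieces. The case $g=h=1$ of Theorem \ref{A} can be deduced from their formula.

\subsection{Completeness}

For a subgroup $\Lambda\subseteq\Z^s$ with saturation $\overline\Lambda$, let $\delta(\Lambda)$ be the least number of generators of the finite group $\overline\Lambda/\Lambda$. Let $\mathsf S_r$ be the Schur module of $\Q^s$ for the partition $(2g,\dots,2g)$ with $r$ parts, and let $\mathsf S=\bigoplus_{r=0}^s\mathsf S_r$. Our main result is that there are no further identities.

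\begin{introtheorem}\label{B}
The ideal of identities in genus $g$ is generated by \textup{(M)}, \textup{(P)} and \textup{(H$_g$)}. The quotient of $\mathsf F_s$ by this ideal is
$$\bigoplus_{\delta(\Lambda)\le g}\Q\,D(\Lambda)\ \oplus\ D_0\cdot\mathsf S .$$
A single substitution with $n=gs+1$ embeds the quotient in $\mathsf{logCH}^*(\oM_{g,n})$, even modulo numerical equivalence.
\end{introtheorem}

For products of at most $g$ cycles, the Hecke relations therefore play no role. For a single cycle, we obtain a statement on every moduli space.

\begin{introtheorem}\label{C}
Let $g\ge1$ and $n\ge2$. The classes $\DR_{g,A}$, where $A\in\Z^n$ runs over the vectors of sum zero up to sign, are linearly independent modulo numerical equivalence.
\end{introtheorem}

By contrast, their pushforwards to $\oM_{g,n}$ depend polynomially on $A$, by results of Pixton and Zagier and of Spelier; see \cite{Sp}.

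\subsection{Abelian varieties}

Let $\oA_g$ be a nonsingular projective toroidal compactification of the moduli space of principally polarized abelian varieties with level 3 structure, chosen as in Section \ref{defs}. Let $G\to\oA_g$ be the universal semi-abelian scheme. Each $a\in\Z^s$ defines a homomorphism $G^s\to G$. On a sufficiently high nonsingular projective model of $G^s$, it extends to a map to a compactification of $G$, and we let $D_a$ stand for the pullback of the zero section. An \emph{identity} is now an element of $\mathsf F_s[\lambda_1,\dots,\lambda_g]$ which vanishes on such a model.

For $I\subseteq\{1,\dots,g\}$, let $\lambda_I=\prod_{i\in I}\lambda_i$, and set $\max\emptyset=0$.

\begin{introtheorem}\label{D}
The ideal of identities for the universal abelian variety is generated by
$$c(\E)c(\E^\vee)-1,\qquad D_0-(-1)^g\lambda_g,\qquad \textup{(M)},\qquad \textup{(P)},\qquad \lambda_{g-h}\cdot\textup{(H$_h$)}\quad(1\le h\le g),$$
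where the first expression stands for its homogeneous components. The quotient is
$$\bigoplus_{h=1}^g\ \bigoplus_{\max I=g-h}\ \bigoplus_{\delta(\Lambda)\le h}\Q\,\lambda_ID(\Lambda)\ \ \oplus\ \bigoplus_{\max I=g}\lambda_I\cdot\mathsf S ,$$
and rational and numerical equivalence agree on it.
\end{introtheorem}

The case $s=0$, which we use, is the theorem of van der Geer \cite{vdG} and Esnault--Viehweg \cite{EV}.

The class $D_{(N,-1)}$ extends the graph of multiplication by $N$. On an abelian scheme the graph is polynomial in $N$, and its coefficients are the projectors of Deninger and Murre \cite{DM}. Bae, Feusi, Iribar L\'opez and Molcho \cite{BFILM} extended this to a fixed model in torus rank at most one. By Theorem \ref{D}, the graphs become linearly independent once all blow-ups are allowed.

\subsection{Example in rank 2}

Write $\mathsf{DDR}(A,B)$ for the pushforward of $\DR_{g,A}\cdot\DR_{g,B}$ to $\oM_{g,n}$. Theorem \ref{A} with $h=1$ says that $\lambda_{g-1}$ annihilates
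$$\mathsf{DDR}(pA,pB)-p^{2g-1}\Big(\mathsf{DDR}(A,pB)+\sum_{j=0}^{p-1}\mathsf{DDR}(pA,B+jA)\Big)+p^{4g-1}\,\mathsf{DDR}(A,B).$$
In genus 1, the nonpolynomial terms of the formula for $\mathsf{DDR}$ in \cite[Section 8]{HMPPS} are multiples of $\gcd(A_\Gamma,B_\Gamma)^2$. If this gcd is nonzero, it is multiplied by $p$ on exactly one of the $p+1$ sublattices of index $p$. These terms therefore satisfy the relation, since $p^2-p(p^2+p)+p^3=0$.

\subsection{Method and scope}

To prove Theorem \ref{A}, we decompose torsion translates of a section by characters. Each character is supported on a small part of the boundary. This step is a Chow-theoretic form of the homotopy lemma of Laumon and Ng\^o \cite{LN}. To prove completeness, we integrate over compactified cosets in the special fibres of degenerations. These integrals are explicit, and they separate the proposed basis.

Our results fall short of a presentation of the full logarithmic tautological ring. For $g\geq 2$, we also do not determine the further relations among products which hold for a particular substitution, for instance for dimension reasons. Nor do we determine the further identities which hold after pushforward to $\oM_{g,n}$.

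\subsection*{Conventions}
We work over $\C$. Chow groups have $\Q$-coefficients, extended to $\C$ when characters appear. An operational class on a proper stack is \emph{numerically trivial} if it has degree zero on all cycles of complementary dimension. This property is preserved by proper pullback, and can be checked after a proper surjective pullback.

\section{Zero loci of sections}

\subsection{Definitions}\label{defs}

We treat curves and abelian varieties together. Let $M$ be a nonsingular proper Deligne--Mumford stack, and let $G\to M$ be a semi-abelian scheme of relative dimension $g$, abelian over a dense open substack $M^\circ$. Its Lie algebra is $\E^\vee$. Let $\cP\to M$ be proper and representable, contain $G$ as an open substack, and carry a $G$-action extending translation. There are two cases.
\begin{enumerate}
\item[(i)] $M=\oM_{g,1}$, $G$ is the Jacobian of multidegree $0$, and $\cP=\cP^\theta_{g,1}$ is the compactified Jacobian of a small nondegenerate stability condition; see \cite{KP} and \cite[Section 1.6]{HMPPS}. The action is by tensor product.
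\item[(ii)] $M=\oA_g$, and $\cP$ is an equivariant compactification of $G$. It exists for suitable cone decompositions by \cite[Section VI.1]{FC}.
\end{enumerate}
The zero section $e:M\to\cP$ is a closed regular embedding with normal bundle $\E^\vee$. It defines an operational class $[e]$ on $\cP$.

\begin{definition}
A \emph{base} is a connected nonsingular projective variety $S$ with a morphism to $M$. A \emph{section} is an element $\sigma\in G(\C(S))$. It is \emph{resolved} if it extends to a morphism $\sigma:S\to\cP$ over $M$. We then set
$$z(\sigma)=\sigma^*[e]=e^![\sigma(S)]\ \in\ \CH^g(S).$$
\end{definition}

Any finite set of sections becomes resolved after a birational modification of $S$. Each argument below involves finitely many sections, and we assume them resolved.

Let $U(\sigma)\subseteq S$ be the domain of definition of $\sigma$ as a rational section of $G$, and let $Z(\sigma)\subseteq U(\sigma)$ be its zero scheme. Since $\cP$ is separated, $U(\sigma)=\sigma^{-1}(G)$ and $Z(\sigma)=\sigma^{-1}(e)$.

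For a homomorphism $\sigma:\Lambda\to G(\C(S))$ and a basis $b_1,\dots,b_m$ of $\Lambda$, put
$$U(\sigma)=\bigcap_j U(\sigma(b_j)),\qquad Z(\sigma)=\bigcap_jZ(\sigma(b_j)),\qquad z(\sigma)=\prod_jz(\sigma(b_j)).$$
The first two are the domain and the zero scheme of a rational section of $\Hom(\Lambda,G)$, so they are independent of the basis. By \cite[Proposition 6.1(a)]{Fu},
\begin{equation}\label{segre}
z(\sigma)=\Big\{c(\E^\vee)^m\cap s\big(Z(\sigma),S\big)\Big\}_{\dim S-gm}.
\end{equation}
Hence $z(\sigma)$ depends neither on the basis nor on the compactification of $G$.

\begin{lemma}\label{compare}
Let $\widetilde{\mathcal M}$ be a nonsingular log modification of $\oM_{g,n}$ on which $\sigma_A$ extends to a morphism to $\cP^\theta_{g,n}$, with $\theta$ small and nondegenerate. Let $S\to\widetilde{\mathcal M}$ be generically finite and surjective, and regard $S$ as a base by keeping the first marking. Then $\DR_{g,A}$ pulls back to $z(\sigma_A)$.
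\end{lemma}

\begin{proof}
By \cite[Section 1.6]{HMPPS}, $\DR_{g,A}$ is the pullback of the zero section of $\cP^\theta_{g,n}$. The Jacobian of multidegree $0$ over $\oM_{g,n}$ is the pullback of $G$. So both classes are given by \eqref{segre}.
\end{proof}

The pullback $\CH^*(\widetilde{\mathcal M})\to\CH^*(S)$ is injective. Relations among the cycles $\DR_{g,A}$ may therefore be checked on $S$.

\subsection{The known relations}

Let $S_{>h}\subseteq S$ be the closed locus where the torus rank of $G$ exceeds $h$.

\begin{lemma}\label{hodge}
A class supported on $S_{>h}$ is annihilated by $\lambda_{g-h}$.
\end{lemma}

\begin{proof}
Let $Y\subseteq S_{>h}$ be a subvariety. After an alteration, $Y$ is nonsingular and the toric part of the generic fibre of $G_Y$ is split. It extends to a closed split subtorus of $G_Y$ by \cite[Section I.2]{FC}. Then $\E^\vee$ has a trivial subbundle of rank greater than $h$, so $\lambda_{g-h}\cap[Y]=0$.
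\end{proof}

\begin{lemma}\label{known}
Let $S$ be a base with generically abelian fibres, and let $\sigma:\Z^s\to G(\C(S))$ be a homomorphism. The classes $D_a=z(\sigma(a))$ satisfy \textup{(M)}, \textup{(P)} and $D_0=(-1)^g\lambda_g$.
\end{lemma}

\begin{proof}
Formula \eqref{segre} gives (M) and the value of $D_0$. Over $S\setminus S_{>0}$, the scheme $G$ is principally polarized abelian, and $[e]=\Theta^g/g!$ for the symmetric theta class trivialized along $e$; see \cite{DM,GZ}. The pullback $\sigma(a)^*\Theta$ is a quadratic form in $a$. So a sum $\sum c_iD_{a_i}$ as in (P) is supported on $S_{>0}$, and Lemma \ref{hodge} applies.
\end{proof}

\subsection{Division by $p$}

Until the end of Section \ref{secA}, let $S$ be a base with generically abelian fibres such that
$$V=G(\C(S))[p]$$
has order $p^{2g}$. This can be arranged by a generically finite cover.

\begin{lemma}\label{divide}
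Let $p\Lambda\subseteq\Lambda'\subseteq\Lambda$ and $\sigma:\Lambda\to G(\C(S))$. Then
$$z(\sigma|_{\Lambda'})=\sum_{T\in\Hom(\Lambda/\Lambda',V)}z(\sigma+T).$$
\end{lemma}

\begin{proof}
By \eqref{segre}, it suffices to show that the schemes $Z(\sigma+T)$ form a disjoint open cover of $Z(\sigma|_{\Lambda'})$.

The restriction map $r:\Hom(\Lambda,G)\to\Hom(\Lambda',G)$ is \'etale, so the zero section is open in its kernel. On $U(\sigma+T)$ we have $\sigma|_{\Lambda'}=r(\sigma+T)$. Hence $Z(\sigma+T)$ is an open subscheme of $Z(\sigma|_{\Lambda'})$.

Let $x$ be a closed point of $Z(\sigma|_{\Lambda'})$. Over $\widehat{\mathcal O}_{S,x}$, the section $\sigma|_{\Lambda'}$ has a unique lift $\tau$ through $r$ which vanishes at $x$. Over the fraction field, $\tau-\sigma$ is a homomorphism $T:\Lambda/\Lambda'\to V$, since $V$ already contains all $p$-torsion points. By separatedness of $\cP$, we have $\sigma+T=\tau$ over $\widehat{\mathcal O}_{S,x}$. Thus $x\in Z(\sigma+T)$. The uniqueness of $\tau$ shows that only one $T$ has this property.
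\end{proof}

\section{Theorem \ref{A}}\label{secA}

\subsection{Translation by torsion points}

\begin{lemma}\label{translate}
Let a semi-abelian variety $H$ over a field of characteristic $0$ act on an algebraic space $Y$ of finite type. Every rational torsion point of $H$ acts trivially on $\CH_*(Y)$.
\end{lemma}

\begin{proof}
As the coefficients are rational, we may assume that the field is algebraically closed. Compactify $H$ to a bundle $\overline H$ of products of projective lines over its abelian quotient $H'$. Then $\CH_0(\overline H)=\CH_0(H')$. Pushforward by multiplication by $N\ne0$ is injective on $\CH_0(H')$ by \cite{Be}. So a torsion point of $H$ has the same class in $\CH_0(\overline H)$ as the origin.

Let $Z\subseteq Y$ be a subvariety. The closure in $\overline H\times Y$ of the family of translates of $Z$ defines a homomorphism $\CH_0(\overline H)\to\CH_*(Y)$. It sends $[y]$ to $[y\cdot Z]$ for $y\in H$, which proves the claim.
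\end{proof}

\subsection{Supports}

For a section $\sigma$ and a character $\chi\in V^\vee=\Hom(V,\C^*)$, define
$$E_\chi(\sigma)=\sum_{T\in V}\chi(T)\,z(\sigma+T),\qquad U_\chi=\bigcup_{\chi(T)\ne1}U(T).$$

\begin{proposition}\label{support}
The class $E_\chi(\sigma)$ restricts to zero on $U_\chi$.
\end{proposition}

\begin{proof}
Consider the fibre product over $S$ of copies of $\cP_S$ indexed by $V$. Let $Y$ be the closure in it of the image of the generic fibre of $G_S$ under $y\mapsto(y+T)_{T\in V}$.

Translation by $T\in V$ extends to an automorphism $t_T$ of $Y$ which permutes the factors. The diagonal action of $G_S$ also preserves $Y$, because $G_S\times_SY$ is reduced with dense generic fibre. Over $U(T)$, the automorphism $t_T$ equals the action of the section $T$, since they agree generically.

Let $\rho:Y\to\cP_S$ be the projection to the factor indexed by $0$, and let $\widetilde\sigma=(\sigma+T)_{T\in V}:S\to Y$. With $\Pi=\sum_T\chi(T)\,t_{T*}$, we have
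$$E_\chi(\sigma)=e^!\rho_*\Pi\,[\widetilde\sigma(S)].$$
It remains to show that $\Pi$ annihilates $\CH_*(Y|_{U_\chi})$.

Let $Z\subseteq Y|_{U_\chi}$ be a subvariety, and let $x$ be the generic point of its image in $U_\chi$. We use induction on the dimension of this image. Choose $T$ with $\chi(T)\ne1$ and $x\in U(T)$. On the fibre $Y_x$, the map $t_T$ is the action of a torsion point of $G_x$. By Lemma \ref{translate}, the class $t_{T*}[Z]-[Z]$ vanishes on $Y_x$. It is therefore represented by a cycle lying over a proper closed subset of $\overline{\{x\}}$. By induction,
$$0=\Pi\big(t_{T*}[Z]-[Z]\big)=\big(\chi(T)^{-1}-1\big)\,\Pi[Z].\qedhere$$
\end{proof}

\begin{lemma}\label{cover}
If $\chi_0,\dots,\chi_h\in V^\vee$ are linearly independent over $\F_p$, the open sets $U_{\chi_j}$ cover $S\setminus S_{>h}$.
\end{lemma}

\begin{proof}
Let $x$ be a closed point of torus rank $h'\le h$. The group $G_x[p]$ has order $p^{2g-h'}$. Since $G[p]$ is \'etale, each of its points lifts over $\widehat{\mathcal O}_{S,x}$, and the lift is an element $T\in V$ with $x\in U(T)$. Such $T$ thus form a subspace of codimension at most $h$ in $V$. Some $\chi_j$ is nontrivial on it.
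\end{proof}

\subsection{Proof of Theorem \ref{A}}

We prove the following statement in both cases of Section \ref{defs}. Theorem \ref{A} then follows from Lemma \ref{compare}.

\begin{proposition}\label{hecke}
For $\sigma:\Z^{h+1}\to G(\C(S))$, the class
$$\sum_{W\subseteq\F_p^{h+1}}(-1)^w\,p^{\binom w2+(2g-h)w}\,z(\sigma|_{\Lambda_W})$$
is supported on $S_{>h}$, and hence annihilated by $\lambda_{g-h}$.
\end{proposition}

\begin{proof}
Let $\sigma_0,\dots,\sigma_h$ be the images of the standard basis. For
$$\chi=(\chi_0,\dots,\chi_h)\in\F_p^{h+1}\otimes V^\vee,$$
let $E_\chi=\prod_jE_{\chi_j}(\sigma_j)$. The subgroup $W\otimes V^\vee$ has order $p^{2gw}$. Its annihilator in $\Hom(\F_p^{h+1},V)$ consists of the maps vanishing on $W$. Orthogonality of characters and Lemma \ref{divide} give
$$\sum_{\chi\in W\otimes V^\vee}E_\chi=p^{2gw}\,z(\sigma|_{\Lambda_W}).$$
A tuple $\chi$ lies in no proper $W\otimes V^\vee$ exactly when its entries are linearly independent. M\"obius inversion on the lattice of subspaces yields
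\begin{equation}\label{moebius}
\sum_W(-1)^{h+1-w}\,p^{\binom{h+1-w}2+2gw}\,z(\sigma|_{\Lambda_W})=\sum_{\chi\ \mathrm{independent}}E_\chi .
\end{equation}
Since $\binom{h+1-w}2=\binom{h+1}2+\binom w2-hw$, the left side is a nonzero multiple of the class in the statement.

By Proposition \ref{support}, the factor $E_{\chi_j}(\sigma_j)$ is supported on $S\setminus U_{\chi_j}$. As $S$ is nonsingular, $E_\chi$ is supported on the intersection of these closed sets. By Lemma \ref{cover}, every term on the right of \eqref{moebius} is supported on $S_{>h}$. The last assertion is Lemma \ref{hodge}.
\end{proof}

\section{Test families}

\subsection{The universal closure}

Identify $G^s$ with $\Hom(\Z^s,G)$. For a finite set $\Sigma\subset\Z^s$, let $\cP^\Sigma$ be the corresponding fibre power over $M$. Let
$$X\subseteq\cP^\Sigma$$
be the closure of the image of $G^s|_{M^\circ}$ under $y\mapsto(y(a))_{a\in\Sigma}$. On the proper stack $X$, we interpret $D_a$ as the pullback of $[e]$ from the factor $a$. We always take $\Sigma$ to contain the vectors under discussion.

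Suppose a base $S$ carries sections $\sigma:\Z^s\to G(\C(S))$ for which $S\dashrightarrow G^s$ is dominant. Then $S\to X$ is surjective. So an expression in the $\lambda_i$ and $D_a$ is numerically trivial on $S$ if and only if it is numerically trivial on $X$.

\subsection{Cosets in a special fibre}

Let $x:\Z^s\to(\Q/\Z)^h$ and $u:\Z^s\to\Z^m$ be homomorphisms. For a subgroup $\Lambda\subseteq\Z^s$ of rank $m$, define
$$\nu_{x,u}(\Lambda)=\begin{cases}|\det(u|_\Lambda)|^{2g-h}&\text{if }x(\Lambda)=0,\\ 0&\text{otherwise.}\end{cases}$$

\begin{proposition}\label{test}
Let $B_0$ be a base of generic torus rank $h$, and let $x,u$ be as above. After replacing $B_0$ by a generically finite cover, there is a nonsingular projective variety $B$ with morphisms $\pi:B\to B_0$ and $B\to X$ over $M$ such that $\dim B=\dim B_0+gm$ and
$$\pi_*\big(D(\Lambda)\cap[B]\big)=\nu_{x,u}(\Lambda)\,[B_0]$$
for every $\Lambda$ of rank $m$ with a basis in $\Sigma$.
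\end{proposition}

\begin{proof}
Let $F$ be an algebraic closure of $\C(B_0)$, and let $R=F[[t]]$ and $K=F((t))$. Since $M$ is nonsingular, the given $F$-point of $M$ extends to an $R$-point with generic point in $M^\circ$.

Choose $N$ with $Nx=0$. After extracting a root of $t$, we have $G(K)[N]\cong(\Z/N)^{2g}$. The subgroup $G(R)[N]\cong G_F[N]$ is free of rank $2g-h$ over $\Z/N$. The quotient is therefore isomorphic to $(\Z/N)^h$, and we lift $x$ to
$$T:\Z^s\to G(K)[N].$$
By properness, $T(a)$ extends to $\overline T(a)\in\cP(R)$. Let $q_a\in\cP_F$ be its special point. By construction,
\begin{equation}\label{coset}
q_a\in G_F\iff x(a)=0 .
\end{equation}

The morphism
$$G_R^s\to\cP^\Sigma,\qquad y\mapsto\big(y(a)\cdot\overline T(a)\big)_{a\in\Sigma}$$
sends the generic fibre into $X$, since there it is $y\mapsto((y+T)(a))_a$. As $G_R^s$ is smooth over $R$, the whole morphism factors through $X$. Restricting to the special fibre and composing with $u$, we obtain
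$$f:G_F^m\to X,\qquad f_a(y)=y(u(a))\cdot q_a .$$
This map is defined over a finite extension of $\C(B_0)$, which we may take to be $\C(B_0)$. Let $B$ be a nonsingular projective model of $G^m_{B_0}$ over $B_0$ on which $f$ is a morphism.

The pushforward in the statement is $[B_0]$ times the degree of $D(\Lambda)$ on the geometric generic fibre $B_F$. Let $a_1,\dots,a_m\in\Sigma$ be a basis of $\Lambda$. There are two cases.
\begin{enumerate}
\item[(i)] Some $x(a_j)\ne0$. The closed set $\cP_F\setminus G_F$ is $G_F$-invariant and contains $q_{a_j}$ by \eqref{coset}. So it contains $f_{a_j}(B_F)$. It misses the zero section, and the degree is $0$.
\item[(ii)] All $x(a_j)=0$. Then $(f_{a_j})_j:B_F\to\cP_F^m$ extends a translate of the endomorphism of $G_F^m$ given by the integer matrix $(u(a_j))_j$. The class $D(\Lambda)$ is the refined fibre over the origin of the nonsingular connected open set $G_F^m$. By conservation of number \cite[Section 10.2]{Fu}, its degree is the degree of that endomorphism. Multiplication by $d$ on $G_F$ has degree $|d|^{2g-h}$. By the Smith normal form, the degree is $|\det(u|_\Lambda)|^{2g-h}$.\qedhere
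\end{enumerate}
\end{proof}

\subsection{Separating lattices}

For $h\ge1$, let $\mathsf B_h$ be the set of subgroups $\Lambda\subseteq\Z^s$ with $\delta(\Lambda)\le h$.

The case $h=0$ requires a different definition. Let $\mathsf Q$ be the quotient of $\mathsf F_s$ by (M) and by the linear forms $\sum c_iD_{a_i}$ appearing in (P). A linear functional on its degree $r$ part $\mathsf Q_r$ is a function of $r$ vectors which is a form of degree $2g$ in each and is invariant under $\mathrm{GL}_r(\Z)$. By Zariski density it is $\mathrm{SL}_r$-invariant. By the first fundamental theorem of invariant theory, $\mathsf Q_r^*$ is the space of forms of degree $2g$ in the maximal minors. This space is zero for $r>s$, and otherwise it is the irreducible representation $\mathsf S_r^*$ of $\mathrm{GL}_s$. Hence
$$\mathsf Q\cong\mathsf S .$$
Since $D_0=0$ in $\mathsf Q$, the $D(\Lambda)$ span $\mathsf Q$. Let $\mathsf B_0$ be any set of subgroups for which they form a basis.

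\begin{lemma}\label{separate}
Fix $0\le h\le g$ and $m$. The functions $(x,u)\mapsto\nu_{x,u}(\Lambda)$, for $\Lambda\in\mathsf B_h$ of rank $m$, are linearly independent.
\end{lemma}

\begin{proof}
Let $h=0$. The functionals $\det(u|_\Lambda)^{2g}$ span a nonzero subspace of $\mathsf Q_m^*$ which is stable under integer matrices, hence under $\mathrm{GL}_s$. By irreducibility they span $\mathsf Q_m^*$, which proves the claim.

Let $h\ge1$, and suppose $\sum c_\Lambda\nu_{x,u}(\Lambda)=0$ for all $x,u$, where the sum is finite and nonempty and all $c_\Lambda\ne0$. Choose $\Lambda_0$ in the sum minimal under inclusion, and let $u:\Z^s\to\overline\Lambda_0\cong\Z^m$ be a retraction. Since $\delta(\Lambda_0)\le h$, there is a map $x_0:\overline\Lambda_0\to(\Q/\Z)^h$ with kernel $\Lambda_0$.

Choose $\ell:\Z^s\to\Z$ which vanishes on $\overline\Lambda_0$ and is nonzero on every $\Lambda\not\subseteq\overline\Lambda_0$ in the sum. Choose a prime $q$ which does not divide the order of $x_0$, and such that $\ell$ remains nonzero modulo $q$ on these $\Lambda$. Put
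$$x=x_0\circ u+(\ell/q,0,\dots,0).$$
The two summands have coprime orders. So a subgroup in the sum on which $x$ vanishes lies in $\overline\Lambda_0$, and then in $\Lambda_0$. By minimality it equals $\Lambda_0$. The relation becomes $c_{\Lambda_0}[\overline\Lambda_0:\Lambda_0]^{2g-h}=0$, a contradiction.
\end{proof}

\subsection{Independence}

For $0\le h\le g$, define a set $\mathsf T_h$ of Hodge monomials as follows.
\begin{enumerate}
\item[(i)] For curves, $\mathsf T_g=\{1\}$, $\mathsf T_0=\{\lambda_g\}$, and the other $\mathsf T_h$ are empty.
\item[(ii)] For abelian varieties, $\mathsf T_h=\{\lambda_I:\max I=g-h\}$.
\end{enumerate}
By Lemma \ref{hodge}, the elements of $\mathsf T_h$ vanish on bases of generic torus rank greater than $h$.

\begin{lemma}\label{bases}
Let $\rho$ be a nontrivial homogeneous linear combination of elements of $\mathsf T_h$. There is a base $B_0$ of generic torus rank $h$ with $\int_{B_0}\rho\ne0$.
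\end{lemma}

\begin{proof}
For curves and $h=g$, take a point parametrizing an irreducible rational curve with $g$ nodes. For curves and $h=0$, attach $g$ elliptic tails to a fixed pointed rational curve, stabilize if $g=1$, and let the tails vary independently over a finite cover of $\oM_{1,1}$. Then $\lambda_g$ is the product of the $g$ classes $\lambda_1$.

For abelian varieties, let $k=g-h$. The classes $\lambda_I$ with $I\subseteq\{1,\dots,k\}$ are linearly independent modulo numerical equivalence on $\oA_k$ by \cite{vdG}. By the moving lemma, $\rho$ has nonzero degree on a subvariety which meets $\mathcal A_k$.

Every abelian variety parametrized by $\mathcal A_k$ occurs as the abelian quotient of a fibre of $G$ over $\oA_g$. So some alteration $B_0$ of this subvariety maps to $\oA_g$ in such a way that $G$ is generically an extension of the universal family of $\mathcal A_k$ by a split torus of rank $h$. By \cite[Section I.2]{FC}, the torus extends over $B_0$, and the quotient is the pullback of the universal semi-abelian scheme of $\oA_k$. The Hodge classes on $B_0$ are thus pulled back from $\oA_k$.
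\end{proof}

\begin{proposition}\label{indep}
The classes $\tau\cdot D(\Lambda)$, for $0\le h\le g$, $\tau\in\mathsf T_h$ and $\Lambda\in\mathsf B_h$, are linearly independent modulo numerical equivalence on $X$.
\end{proposition}

\begin{proof}
Suppose a nontrivial combination is numerically trivial. We may assume it is homogeneous of codimension $d$. Let $h$ be the largest index which occurs, and let $m$ be the largest rank of a subgroup occurring with this $h$. Write the terms of index $h$ and rank $m$ as $\sum_\Lambda\rho_\Lambda D(\Lambda)$, where the $\rho_\Lambda$ have degree $d-gm$.

Let $B_0$ be any base of dimension $d-gm$ and generic torus rank $h$. We integrate the combination over the variety $B$ of Proposition \ref{test}. The Hodge classes on $B$ are pulled back from $B_0$. Terms of smaller index vanish by Lemma \ref{hodge}. Terms of index $h$ and smaller rank vanish because their Hodge factors have degree greater than $\dim B_0$. We are left with
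$$\sum_\Lambda\Big(\int_{B_0}\rho_\Lambda\Big)\,\nu_{x,u}(\Lambda)=0 .$$
Passing to a cover of $B_0$ only multiplies this equation by the degree of the cover. So it holds on the original $B_0$, for all $x$ and $u$.

By Lemma \ref{separate}, $\int_{B_0}\rho_\Lambda=0$ for every $\Lambda$ and every such $B_0$. This contradicts Lemma \ref{bases}.
\end{proof}

\section{Theorems \ref{B}, \ref{C} and \ref{D}}

\subsection{Spanning}

\begin{lemma}\label{span}
Let $h\ge1$. Modulo \textup{(M)} and \textup{(H$_h$)}, every $D(\Lambda)$ is a linear combination of elements $D(\Lambda')$ with $\Lambda'\in\mathsf B_h$.
\end{lemma}

\begin{proof}
We use induction on $[\overline\Lambda:\Lambda]$. If $\delta(\Lambda)>h$, there are a prime $p$ and a subgroup $\Lambda\subset\Lambda^+\subseteq\overline\Lambda$ with $\Lambda^+/\Lambda\cong\F_p^{h+1}$. Choose a basis $b_1,\dots,b_m$ of $\Lambda^+$ such that
$$\Lambda=\langle pb_1,\dots,pb_{h+1},\,b_{h+2},\dots,b_m\rangle .$$
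Multiply (H$_h$) for $(b_1,\dots,b_{h+1})$ by $D_{b_{h+2}}\cdots D_{b_m}$. The term $W=0$ is $D(\Lambda)$, with coefficient $1$. All other terms belong to subgroups of $\overline\Lambda$ which strictly contain $\Lambda$.
\end{proof}

Modulo (M), a monomial $D_{a_1}\cdots D_{a_m}$ equals $D_0^{m-r}D(\Lambda)$, where $\Lambda$ is generated by the $a_j$ and has rank $r$. Modulo (M) and (P), a product $D_0Q$ depends only on the class of $Q$ in $\mathsf Q$. By Lemma \ref{span}, the quotient of $\mathsf F_s$ by (M), (P) and (H$_g$) is therefore spanned by
\begin{equation}\label{basis}
D(\Lambda)\quad(\Lambda\in\mathsf B_g),\qquad D_0\,D(\Lambda)\quad(\Lambda\in\mathsf B_0).
\end{equation}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{B}]
The elements (M), (P) and (H$_g$) are identities, by Lemmas \ref{compare} and \ref{known} and Theorem \ref{A}. It remains to find a substitution under which the elements \eqref{basis} are numerically independent.

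Take $n=gs+1$, with markings $x_1$ and $y_{ij}$ for $1\le i\le s$ and $1\le j\le g$. Let $\varphi$ send the $i$th basis vector to the vector with line bundle
$$\mathcal O(y_{i1}+\dots+y_{ig}-gx_1).$$
By Jacobi inversion, $\mathcal M_{g,n}\to G^s$ is dominant. By Lemma \ref{compare}, a combination of the elements \eqref{basis} which is numerically trivial on a log modification of $\oM_{g,n}$ is numerically trivial on $X$. Since $D_0=(-1)^g\lambda_g$, Proposition \ref{indep} shows that its coefficients vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
For $g=1$, the substitution just used identifies $\Z^{n-1}$ with the vectors of sum zero. Every subgroup of rank one lies in $\mathsf B_1$, so the claim follows from Theorem \ref{B}.

Let $g\ge2$, and suppose $\sum_{A\in\Sigma}c_A\DR_{g,A}$ is numerically trivial, with $\Sigma$ containing at most one of each pair $\pm A$. Let $Y\subseteq\cP^\Sigma$ be the closure of the image of $\mathcal M_{g,n}$ under the sections $\sigma_A$. Then $\sum c_AD_A$ is numerically trivial on $Y$.

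The sections extend over the curves of compact type. So $Y$ contains the image of the stratum $\mathcal M_{1,n+1}\times\mathcal M_{g-1,1}$, where all markings lie on the elliptic component. Over $\oM_{1,n+1}\times\oM_{g-1,1}$, the group $G$ is the product of the two Jacobians, and $\sigma_A=(\sigma^1_A,0)$ with $\sigma^1_A$ the section in genus 1.

Choose alterations $S_1\to\oM_{1,n+1}$ and $S_2\to\oM_{g-1,1}$, with the $\sigma_A^1$ resolved on $S_1$. Choose a modification $B$ of $S_1\times S_2$ which maps to $Y$. By \eqref{segre}, we may compute $z(\sigma_A)$ on $B$ using the product of compactifications of the two Jacobians. This gives
$$z(\sigma_A)=(-1)^{g-1}\,z(\sigma^1_A)\times\lambda_{g-1}.$$
The class $\lambda_{g-1}$ is not numerically trivial on $S_2$, by Lemma \ref{bases} in genus $g-1$. Hence $\sum c_Az(\sigma_A^1)$ is numerically trivial on $S_1$. The variety $S_1$ dominates the $(n-1)$-fold power of the universal elliptic curve. Proposition \ref{indep} in genus 1 shows that all $c_A$ vanish.
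\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
The relation $c(\E)c(\E^\vee)=1$ holds by \cite{EV}. The other relations hold by Lemma \ref{known} and Proposition \ref{hecke}, applied on a generically finite cover of a model of $G^s$.

Modulo the first relation, $\Q[\lambda_1,\dots,\lambda_g]$ is spanned by the $\lambda_I$. Using (M) and $D_0=(-1)^g\lambda_g$, the quotient by all the listed relations is spanned by the products $\lambda_ID(\Lambda)$.

If $\max I=g-h$ with $h\ge1$, then $\lambda_I$ is a multiple of $\lambda_{g-h}$, and Lemma \ref{span} reduces us to $\Lambda\in\mathsf B_h$. If $\max I=g$, then (P) reduces us to $\Lambda\in\mathsf B_0$. The remaining products are numerically independent by Proposition \ref{indep}.
\end{proof}

\end{document}
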